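\documentclass[10pt,reqno]{amsart}
\usepackage{amsfonts,amssymb}

\title[Everywhere singular solutions with finite energy]{Everywhere singular solutions with finite energy of the supercritical Lane--Emden problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\sech}{sech}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]

\begin{document}

\begin{abstract}
Let $N\ge3$ and let $p$ be slightly larger than $\frac{N+2}{N-2}$. In every smooth bounded domain $\Omega\subset\RR^N$ we find positive weak solutions $u\in H^1_0(\Omega)\cap L^{p+1}(\Omega)$ of $\Delta u+u^p=0$ which are unbounded in every open subset of $\Omega$. Their energy can be arbitrarily small. More generally, any closed set can be prescribed as the singular set, up to isolated points, and there are solutions with just six singular points. Hence stationarity cannot be removed from Pacard's partial regularity theorem, and Pohozaev's nonexistence theorem is false in the energy space.
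\end{abstract}

\maketitle

\section{Introduction and statement of main results}

Consider, in a smooth bounded domain $\Omega\subset\RR^N$ with $N\ge3$, the problem
\begin{equation}\label{P}
\left\{\begin{array}{rll}
\Delta u+u^p&=0\quad&\hbox{in }\Omega,\\
u&>0&\hbox{in }\Omega,\\
u&=0&\hbox{on }\partial\Omega,
\end{array}\right.
\end{equation}
where $p>1$. The associated energy $\int_\Omega\frac12|\nabla u|^2-\frac1{p+1}|u|^{p+1}$ is a $C^1$ functional on $H^1_0(\Omega)\cap L^{p+1}(\Omega)$. We call its positive critical points \emph{finite energy solutions} of \eqref{P}. They are the positive functions $u$ in this space such that
\[
\int_\Omega(\nabla u\cdot\nabla v-u^pv)\,dx=0\quad\hbox{for all }v\in H^1_0(\Omega)\cap L^{p+1}(\Omega).
\]
If $p\le p_S:=\frac{N+2}{N-2}$, they are classical solutions, see \cite{BK}.

For $p>p_S$ there are two fundamental theorems, and each assumes more than finite energy. Pohozaev \cite{Poh} proved that \eqref{P} has no \emph{classical} solution if $\Omega$ is star-shaped. Pacard \cite{Pac2} proved that a solution which is \emph{stationary}, that is, critical also under deformations of the independent variable, is smooth in $\Omega$ outside a closed set of Hausdorff dimension at most $N-2\frac{p+1}{p-1}$.

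Does nonexistence hold for all finite energy solutions? Does finite energy alone imply some partial regularity? We know of no earlier answer to either question. We show here that both answers are negative, in every dimension, as soon as $p$ crosses $p_S$.

\begin{definition}
The singular set of a finite energy solution $u$ is the set of points $x\in\bar\Omega$ such that $u\notin L^\infty(\Omega\cap B(x,r))$ for every $r>0$.
\end{definition}

This set is closed, and $u$ is of class $C^2$ in the rest of $\bar\Omega$.

\begin{theorem}\label{th1}
There is $p_N>p_S$, depending only on $N$, such that for $p_S<p<p_N$ and every smooth bounded domain $\Omega$, problem \eqref{P} has
\begin{itemize}
\item[(a)] a finite energy solution whose singular set consists of six points of $\Omega$;
\item[(b)] a finite energy solution whose singular set is $\bar\Omega$.
\end{itemize}
\end{theorem}

\subsection{The parallel with harmonic maps and with solutions of infinite energy}
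Stationary harmonic maps are partially regular, by the work of Evans \cite{Ev} and Bethuel \cite{Be}. On the other hand, Rivi\`ere \cite{Ri} obtained weakly harmonic maps of finite energy from $B^3$ to $S^2$ which are everywhere discontinuous, by inserting infinitely many pairs of singular points. Theorem \ref{th1}(b) is the counterpart of his result for \eqref{P}.

Distributional solutions of \eqref{P} with large singular sets have been known for a long time. Interior singularities were prescribed by Pacard \cite{Pac1}, Mazzeo and Pacard \cite{MP}, and Chen and Lin \cite{CL}. For the related singular Yamabe problem, see \cite{Sc,MPU} and the recent paper \cite{LZ}. Boundary singularities were prescribed by del Pino, Musso and Pacard \cite{DMP}, whose range of exponents has been enlarged in \cite{AKW,SZ}. In all these constructions $p$ is at most the Sobolev exponent for the number of variables of the singular model, and the energy is infinite. Finite energy solutions with one singular point, for related supercritical problems, are obtained in \cite{Re,DD} by perturbing a radial singular solution.

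We take our strategy from \cite{DMP}, which builds on \cite{Pac1,MP}. For $p$ slightly above a critical exponent, one first produces by perturbation a \emph{basic cell}, that is, a singular solution with fast decay at infinity. A concentrated copy of the cell is as singular as the original, but is negligible away from its center. Such copies can then be added one after another along a dense sequence of points.

\subsection{The basic cell: six singular points and fast decay}
For $p>p_S$, the radial solution
\[
c_p|x|^{-a},\qquad a=\frac2{p-1},\qquad c_p=[a(N-2-a)]^{\frac1{p-1}},
\]
has finite energy near the origin, but it decays too slowly. In fact there is no cell of finite energy with only one singular point, since the Pohozaev identity centered at that point would still hold. With several points the situation is different.

\begin{proposition}\label{cell}
For $p_S<p<p_N$ there is a positive distributional solution $u_1$ of $\Delta u+u^p=0$ in $\RR^N$, with $\nabla u_1\in L^2(\RR^N)$ and $u_1\in L^{p+1}(\RR^N)$, which is smooth outside six points $z_1,\dots,z_6$. It is comparable to $|x-z_i|^{-a}$ near $z_i$, and to $|x|^{2-N}$ near infinity.
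\end{proposition}

The cell consists of three \emph{dipoles}. A dipole has two singular points and is modeled on the conformal factor of the round cylinder. Its linearized equation has two obstructions, one even and one odd under the exchange of the poles.

The even obstruction is removed by balancing $p-p_S$ against the interaction with the other two dipoles. This is possible because of a favorable sign, found in Lemma \ref{sign}. We use three dipoles because with two the balancing equations would be degenerate. The odd obstruction is never computed. It changes sign when the dipole makes half a turn, so it can be removed by a topological argument.

Cylinders are glued at $p=p_S$ in the dipole construction of Mazzeo, Pollack and Uhlenbeck \cite{MPU}. For smooth bubbles, the balance between $p-p_S$ and the interactions is familiar from \cite{BLR,DFM}.

\subsection{Solutions with prescribed singular set: general statement}
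Theorem \ref{th1}(b) is a special case of the next result.

\begin{theorem}\label{th2}
Let $p_S<p<p_N$ and let $\mathcal A\subset\bar\Omega$ be closed and nonempty. Then \eqref{P} has finite energy solutions, of arbitrarily small norm in $H^1_0(\Omega)\cap L^{p+1}(\Omega)$, with singular set $\mathcal A\cup\mathcal D$, where $\mathcal D\subset\Omega$ is countable and accumulates only on $\mathcal A$. If $\mathcal A$ is the closure of an open subset of $\Omega$, the singular set can be taken to be exactly $\mathcal A$.
\end{theorem}

Partial regularity also fails for $\frac{k+2}{k-2}<p<p_k$, whenever $3\le k\le N$. Indeed, apply Theorem \ref{th1}(b) in a ball of $\RR^k$ containing the projection of $\Omega$, and add $N-k$ dummy variables. This gives a positive solution of the equation in $H^1(\Omega)\cap L^{p+1}(\Omega)$ which is nowhere locally bounded. Our method is perturbative, and we make no claim about other supercritical exponents.

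In \S2 we turn sums of dipoles into solutions, with estimates that do not depend on the number of dipoles. The simplest case gives Proposition \ref{cell}. In \S3 we add cells inductively and pass to the limit.

\section{Sums of dipoles: proof of Proposition \ref{cell}}

In this section $\Omega$ is either a smooth bounded domain or $\RR^N$. We write
\[
\nu=\frac{N-2}2,\qquad \omega=\sqrt{N-2},\qquad \kappa=\nu-a,\qquad \beta=\nu^2-\kappa^2=c_p^{p-1}.
\]
Then $p\downarrow p_S$ means $\kappa\downarrow0$, and $(p-1)\beta=\omega^2+2\kappa$. We always assume $0<\kappa\le\frac18$. Constants $C$ depend only on $N$. In this section $o(\cdot)$ and $O(\cdot)$ refer to $\kappa\to0$, with rates depending only on $N$.

\subsection{Dipoles and cylindrical coordinates}
Let $\CC=\RR\times S^{N-1}$, with the product metric. For $y\in\RR^N\setminus\{\pm e_1\}$ define $(t,\theta)\in\CC$ by
\[
e^t\theta=z:=e_1+\frac{2(y-e_1)}{|y-e_1|^2}.
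\]
Then $e^t=|y+e_1|/|y-e_1|$, and $y=\infty$ corresponds to the point $(0,e_1)$. Moreover $dt^2+d\theta^2=\Lambda^2dy^2$, where
\begin{equation}\label{Lam}
\Lambda=\frac2{|y-e_1|\,|y+e_1|}=\frac{|z-e_1|^2}{2|z|}=\cosh t-\theta_1 .
\end{equation}
The model dipole is
\[
U(y)=c_p\,\Lambda^\nu(\cosh t)^{-\kappa}.
\]
It is asymptotic to $c_p|y\mp e_1|^{-a}$ at its \emph{poles} $\pm e_1$. Uniformly in $\kappa$, we have $U\le C|y|^{2-N}$ for $|y|\ge2$, and $|y|^{N-2}U\to2^\nu c_p$ at infinity. Since $a(p+1)=2a+2=N-2\kappa$, it follows that $U\in L^{p+1}(\RR^N)$. We also have
\begin{equation}\label{Phi}
1/U\le C\,\Phi,\qquad \Phi:=\Lambda^{-\nu}(\cosh t)^{1/8}.
\end{equation}
Near $(0,e_1)$, the function $\Phi$ is comparable to the distance to that point raised to the power $2-N$. For $|t|\ge1$ it is at most $Ce^{-3|t|/8}$. In particular $\Phi\in L^1(\CC)$.

By conformal covariance, $\Delta_y(\Lambda^\nu v)=\Lambda^{\nu+2}(\partial_t^2+\Delta_{S^{N-1}}-\nu^2)v$. Hence, for any coefficient $Q$ and any $w>0$,
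\begin{multline}\label{conf}
\frac{\Delta_y(Uw)+Q\,(Uw)^p}{\Lambda^2U}=\partial_t^2w+\Delta_{S^{N-1}}w-2\kappa\tanh t\,\partial_tw\\
-\beta w-\kappa(1+\kappa)\sech^2t\;w+\beta KQw^p,
\end{multline}
where $K=(1-\theta_1\sech t)^{\kappa(p-1)}$. For $\kappa=0$ and $Q=1$, the right hand side vanishes at $w=1$, and its linearization there is
\[
L=\partial_t^2+\Delta_{S^{N-1}}+\omega^2 .
\]
The two obstructions to inverting $L$ on decaying functions are
\[
A(f)=\int_\CC f\cos\omega t,\qquad B(f)=\int_\CC f\sin\omega t .
\]

\begin{lemma}\label{sign}
The numbers
\[
c_1=A\big(\sech^2t-(N-2)\log(1-\theta_1\sech t)\big),\qquad c_2=2^\nu\nu^2p_S\,A(\Lambda^{-\nu})
\]
are positive.
\end{lemma}

\noindent{\bf Proof.} The Fourier transform of $\sech t$ is $\pi\sech(\pi s/2)>0$. Taking convolutions, we get $\int_\RR\sech^kt\cos\omega t\,dt>0$ for every $k\ge1$. The series
\[
-\log(1-\theta_1\sech t)=\sum_{k\ge1}\frac{\theta_1^k\sech^kt}k
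\]
converges absolutely in $L^1(\CC)$. The functional $A$ vanishes on the terms with $k$ odd and is positive on the others. So $c_1>0$.

By \eqref{Lam}, $\Lambda^{-\nu}=2^\nu|z|^\nu|z-e_1|^{2-N}$. By Newton's theorem its mean in $\theta$ is $2^\nu e^{-\nu|t|}$. Finally, $\int_\RR e^{-\nu|t|}\cos\omega t\,dt=2\nu/(\nu^2+\omega^2)>0$. \qed

\medskip
We set
\[
m_*=c_1/c_2,\qquad I=[\tfrac34m_*,\tfrac54m_*].
\]
For functions on $\CC$ we use the norms
\[
\|f\|_q=\|e^{|t|/4}f\|_{L^q(\CC)},\qquad \|f\|_Y=\|f\|_2+\|f\|_N,
\]
\[
\|\psi\|_X=\|\psi\|_{L^\infty}+\|\psi\|_Y+\|\partial_t\psi\|_Y .
\]
They define Banach spaces $Y$ and $X$, where the elements of $X$ are required to be continuous. Note that $\|f\|_{L^1(\CC)}\le C\|f\|_2$ and that $e^{-3|t|/8}\in Y$.

Let $R_\alpha$ be the rotation by the angle $\alpha$ in the plane $P=\RR^2\times\{0\}\subset\RR^N$. The half turn $y\mapsto R_\pi y$ exchanges the poles and preserves $U$ and $K$. On $\CC$ it acts as the isometry
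\[
\iota(t,\theta)=(-t,\theta_1,-\theta_2,\theta_3,\dots,\theta_N).
\]

\subsection{Clusters and configurations}
Let $v_1,v_2,v_3\in P$ be the vertices of an equilateral triangle with side $1$ and center $0$. Given $(m_1,m_2,m_3)\in I^3$, define positive numbers $\tau_j$ by $2\tau_j\tau_k=m_j+m_k-m_l$ for $\{j,k,l\}=\{1,2,3\}$. They depend continuously on the $m_j$, lie between $1/C$ and $C$, and satisfy
\begin{equation}\label{tau}
\tau_j\sum_{k\ne j}\tau_k=m_j .
\end{equation}
The \emph{cluster} with center $\xi$, size $\ve>0$ and parameters $m_j\in I$, $\alpha_j\in\RR$ consists of the three dipoles
\begin{equation}\label{coord}
U_j(x)=\ell_j^{-a}U(y),\qquad x=x_j+\ell_jR_{\alpha_j}y,
\end{equation}
where
\[
x_j=\xi+\ve v_j,\qquad \ell_j=\ve\,(\kappa^{1/2}\tau_j)^{1/\nu}.
\]
We take $\kappa$ so small that $\ell_j\le\ve/10$. For all values of the parameters, the six poles then lie in the two-dimensional disc $\{x\in\xi+P:|x-\xi|\le\ve\}$, which we call the \emph{disc} of the cluster. Moreover,
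\begin{equation}\label{small}
\begin{gathered}
U_j(x)\le C\ve^{N-2-a}|x-\xi|^{2-N}\quad\hbox{if }|x-\xi|\ge2\ve,\\
\int_{\RR^N}U_j^{p+1}\le\ve^{2\kappa}\int_{\RR^N}U^{p+1}.
\end{gathered}
\end{equation}

A \emph{configuration} is a family of $n$ clusters whose discs are disjoint and contained in $\Omega$. Its centers and sizes are fixed, while its parameters $(m,\alpha)\in I^{3n}\times\RR^{3n}$ are left free. We number its dipoles $U_1,\dots,U_{3n}$. Through \eqref{coord}, each dipole has its own cylindrical coordinates. A function carrying the index $j$ is regarded as a function on $\RR^N$ or on $\CC$ by means of the coordinates of $U_j$.

Let $\psi=(\psi_j)\in X^{3n}$ with $|\psi_j|\le\frac12$, and put
\[
V_j=U_j(1+\psi_j),\qquad V=\sum_jV_j .
\]
Let $h$ be the harmonic function in $\Omega$ equal to $V$ on $\partial\Omega$, with $h=0$ if $\Omega=\RR^N$. Define
\[
Q[\psi]=\frac{(V-h)_+^p}{\sum_kV_k^p}\quad\hbox{in }\Omega,\qquad Q[\psi]=0\quad\hbox{outside }\Omega .
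\]
We write $Q_j[\psi]$ for this function in the coordinates of $U_j$. We will solve the system
\begin{equation}\label{sys}
\Delta V_j+Q[\psi]\,V_j^p=0\quad\hbox{away from the poles of }U_j,\qquad j=1,\dots,3n .
\end{equation}
The sum of these equations says that $u=V-h$ solves $\Delta u+u_+^p=0$ in $\Omega$, away from the poles. By \eqref{conf}, the system holds if $L\psi_j=F_j(\psi)$ on $\CC$ for all $j$, where
\begin{align*}
F_j(\psi)={}&2\kappa(\tanh t\,\partial_t\psi_j-\psi_j)+\kappa(1+\kappa)\sech^2t\,(1+\psi_j)\\
&-\beta(KQ_j[\psi]-1)(1+\psi_j)^p-\beta\big[(1+\psi_j)^p-1-p\psi_j\big].
\end{align*}

To measure the influence of the boundary and of the other dipoles on $U_j$, let $\mu=\sup_{\RR^N\setminus\Omega}\sum_kU_k$, with $\mu=0$ if $\Omega=\RR^N$, and set
\[
\Gamma=\frac{\sum_kU_k}{\max_kU_k},\qquad \rho_j=\min\Big\{1,\frac{\mu+\sum_{k\ne j}U_k}{U_j}\Big\},\qquad E_j=\Gamma^p\rho_j .
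\]
We have $1\le\Gamma\le3n$, and the other dipoles are bounded near the poles of $U_j$. So \eqref{Phi} gives
\begin{equation}\label{crude}
E_j\le C'e^{-3|t|/8},
\end{equation}
where $C'$ depends on $\kappa$, $\Omega$ and the configuration, but not on $(m,\alpha)$.

Let $\hat E_j$ and $\hat Q_j$ be the functions $E_j$ and $Q_j[0]$ obtained when $\Omega$ is replaced by $\RR^N$ and only the cluster containing $U_j$ is kept.

\begin{definition}
A configuration is admissible if, for every $j$,
\[
\sup_{(m,\alpha)}\big(\|E_j-\hat E_j\|_Y+\|Q_j[0]-\hat Q_j\|_Y\big)<\kappa^2 .
\]
\end{definition}

\begin{proposition}\label{main}
There is $\kappa_N>0$, depending only on $N$, with the following property. If $0<\kappa<\kappa_N$, then for every admissible configuration there are parameters $(m,\alpha)$ and $\psi\in X^{3n}$, with $|\psi_j|\le\frac12$, such that $u=V-h$ is a positive distributional solution of $\Delta u+u^p=0$ in $\Omega$, with $\nabla u\in L^2(\Omega)$ and $u\in L^{p+1}(\Omega)$. If $\Omega$ is bounded, $u$ is a finite energy solution of \eqref{P}.
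\end{proposition}

We let $p_N$ be the exponent corresponding to $\kappa_N$. A single cluster in $\Omega=\RR^N$ is trivially admissible, so Proposition \ref{cell} is a special case of Proposition \ref{main}.

\subsection{Proof of Proposition \ref{main}}
We need four lemmas. Fix $Z_1,Z_2\in C_c^\infty(\RR)$, respectively even and odd functions of $t$, with $A(Z_1)=B(Z_2)=1$.

\begin{lemma}\label{lin}
There is a linear operator $T:Y\to X\cap W^{2,N}_{loc}(\CC)$ such that
\[
L\,Tf=f-A(f)Z_1-B(f)Z_2,\qquad T(f\circ\iota)=(Tf)\circ\iota,
\]
\[
\|Tf\|_2+\|\partial_tTf\|_2\le C\|f\|_2,\qquad \|Tf\|_X\le C\|f\|_Y .
\]
\end{lemma}

The next two lemmas involve the functions
\[
g_j=E_j+\kappa\big(\sech^2t+|\log(1-\theta_1\sech t)|\big).
\]

\begin{lemma}\label{point}
For any configuration, and for $\psi,\tilde\psi\in X^{3n}$ with components bounded by $\frac12$, we have almost everywhere
\[
|Q_j[\psi]-1|\le CE_j,\qquad |F_j(0)|\le Cg_j,
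\]
and, with $\phi=\psi-\tilde\psi$,
\begin{equation}\label{lip}
|F_j(\psi)-F_j(\tilde\psi)|\le Cg_j\max_k\|\phi_k\|_{L^\infty}+C\kappa|\partial_t\phi_j|+C(\kappa+|\psi_j|+|\tilde\psi_j|)\,|\phi_j| .
\end{equation}
\end{lemma}

\begin{lemma}\label{err}
For any admissible configuration and all $(m,\alpha)$,
\begin{gather}
\|g_j\|_Y=o(1),\qquad \|g_j\|_2^2=o(\kappa),\qquad \|g_j\|_{L^1(\CC)}=O(\kappa),\label{g}\\
A(F_j(0))=\kappa\,c_2\,(m_*-m_j)+o(\kappa).\label{bal}
\end{gather}
\end{lemma}

\begin{lemma}\label{top}
Let $A_j,B_j$, $1\le j\le d$, be continuous real functions of $(m,\alpha)\in I^d\times\RR^d$. Assume that $(m_*-m_j)A_j>0$ whenever $m_j\in\partial I$. Assume also that, for each $j$, adding $\pi$ to $\alpha_j$ changes $B_j$ into $-B_j$ and leaves the other $2d-1$ functions unchanged. Then the $2d$ functions have a common zero.
\end{lemma}

We first show how the lemmas give the result.

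\medskip
\noindent{\bf Conclusion of the proof of Proposition \ref{main}.}
Give $X^{3n}$ the norm $\|\psi\|=\max_j\|\psi_j\|_X$, and consider the fixed point problem
\begin{equation}\label{fp}
\psi_j=TF_j(\psi),\qquad j=1,\dots,3n .
\end{equation}
By Lemmas \ref{lin}--\ref{err}, the right hand side has norm $o(1)$ at $\psi=0$, and has Lipschitz constant at most $Cr+o(1)$ on the ball $\|\psi\|\le r\le\frac12$. Fix a small $r$, depending only on $N$. For small $\kappa$, problem \eqref{fp} has a unique solution $\psi=\psi(m,\alpha)$ in this ball, and $\|\psi\|=o(1)$. Put
\[
A_j(m,\alpha)=A(F_j(\psi)),\qquad B_j(m,\alpha)=B(F_j(\psi)).
\]
We check that these functions satisfy the hypotheses of Lemma \ref{top}.

\emph{Continuity.} Fix $\psi$ in the ball and take a convergent sequence of parameters. Since the $\psi_k$ are continuous, $h$ converges uniformly and $Q_j[\psi]$ converges almost everywhere. By Lemma \ref{point}, \eqref{crude} and dominated convergence, $F_j(\psi)$ converges in $Y$. The contraction is uniform in the parameters, so its fixed point is continuous in them. Hence so are $A_j$ and $B_j$.

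\emph{Symmetry.} Replace $\alpha_j$ by $\alpha_j+\pi$ and $\psi_j$ by $\psi_j\circ\iota$. As functions of $x$, all the $V_k$ are unchanged, and so is $Q[\psi]$. Thus $F_j$ becomes $F_j\circ\iota$, and the other $F_k$ stay the same. Since $T$ commutes with $\iota$, uniqueness shows that this operation takes the fixed point to the fixed point for the new angle. Finally, $A(f\circ\iota)=A(f)$ and $B(f\circ\iota)=-B(f)$.

\emph{Sign of $A_j$.} The first estimate of Lemma \ref{lin}, and Lemma \ref{point} with $\tilde\psi=0$, give
\[
\|\psi_j\|_2+\|\partial_t\psi_j\|_2\le C\|g_j\|_2+o(1)\big(\|\psi_j\|_2+\|\partial_t\psi_j\|_2\big).
\]
By \eqref{g}, the left hand side is therefore $o(\kappa^{1/2})$. Using \eqref{lip} again,
\[
\|F_j(\psi)-F_j(0)\|_{L^1}\le o(1)\|g_j\|_{L^1}+C\kappa\big(\|\psi_j\|_2+\|\partial_t\psi_j\|_2\big)+C\|\psi_j\|_2^2=o(\kappa).
\]
Together with \eqref{bal}, this yields $A_j=\kappa c_2(m_*-m_j)+o(\kappa)$. So the sign condition holds for $\kappa$ below some $\kappa_N$ which depends only on $N$.

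By Lemma \ref{top} we can choose $(m,\alpha)$ so that all $A_j$ and $B_j$ vanish. Then $L\psi_j=F_j(\psi)$, and \eqref{sys} holds.

It remains to check that the energy is finite. The coefficient $Q[\psi]$ is bounded, and $V_j\le\frac32U_j$. By rescaled interior estimates, $V_j$ is $C^1$ away from its poles. Its gradient is at most a constant times $s^{-a-1}$ at small distance $s$ from a pole, and at most a constant times $|x|^{1-N}$ near infinity. Since $2a+2<N$, we get $\nabla V_j\in L^2(\RR^N)$. Hence $\nabla u\in L^2(\Omega)$ and $u\in L^{p+1}(\Omega)$, and $u\in H^1_0(\Omega)$ if $\Omega$ is bounded.

Points have zero capacity, so $\Delta u+u_+^p=0$ holds in distributions in all of $\Omega$. If $\Omega=\RR^N$, then $u=V>0$. If $\Omega$ is bounded, by density we may test with any element of $H^1_0\cap L^{p+1}$. Testing with $u_-$ gives $u\ge0$. Being superharmonic and unbounded, $u$ is positive. \qed

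\medskip
We now prove the lemmas.

\medskip
\noindent{\bf Proof of Lemma \ref{lin}.}
Let $\tilde f=f-A(f)Z_1-B(f)Z_2$, so that $A(\tilde f)=B(\tilde f)=0$. Expand $\tilde f$ in an orthonormal basis of eigenfunctions of $-\Delta_{S^{N-1}}$, with eigenvalues $\lambda_0=0$ and $\lambda_l\ge N-1$ for $l\ge1$. Call the coefficients $f_l(t)$. We define $Tf$ by its coefficients $w_l$.

For $l\ge1$ we have $b_l:=(\lambda_l-\omega^2)^{1/2}\ge1$, and we put $w_l=-(2b_l)^{-1}e^{-b_l|\cdot|}*f_l$. For $l=0$ we put
\[
w_0(t)=\frac1\omega\int_{-\infty}^t\sin(\omega(t-s))f_0(s)\,ds=-\frac1\omega\int_t^\infty\sin(\omega(t-s))f_0(s)\,ds .
\]
The two expressions agree because $A(\tilde f)=B(\tilde f)=0$. Use the first for $t\le0$ and the second for $t\ge0$. Then, for all $l\ge0$,
\[
e^{|t|/4}(|w_l|+|w_l'|)\le C\,e^{-|\cdot|/4}*\big(e^{|\cdot|/4}|f_l|\big).
\]
Young's inequality and Parseval's identity give the first estimate. The equation and the symmetry follow from the formulas.

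By local elliptic regularity, for every $i\in\mathbb Z$,
\[
\|Tf\|_{W^{2,N}(\{|t-i|<1\})}\le C\|Tf\|_{L^2(\{|t-i|<2\})}+C\|\tilde f\|_{L^N(\{|t-i|<2\})}.
\]
Multiply by $e^{|i|/4}$ and take the $\ell^N$ norm in $i$. The embeddings $\ell^2\subset\ell^N$ and $W^{2,N}\subset C^0$ give the second estimate. \qed

\medskip
\noindent{\bf Proof of Lemma \ref{point}.}
Let a dot denote the derivative with respect to $\psi$ in a direction whose components are bounded by $1$. We claim that
\begin{equation}\label{Q}
|Q-1|+|\dot Q|\le CE_j .
\end{equation}
We have $|\dot V_k|\le2V_k$. By the maximum principle, $|\dot h|\le2h$ and $0\le h\le\frac32\mu$. Both $Q$ and $\dot Q$ vanish where $h\ge V$. Therefore
\[
Q+|\dot Q|\le C\,\frac{V^p}{\sum_kV_k^p}\le C\,\Gamma^p ,
\]
which proves \eqref{Q} where $\rho_j\ge\frac1{10}$.

A point where $\rho_j<\frac1{10}$ lies in $\Omega$, since $U_j>\mu$ there. At such a point put $r_0=h/V_j$, and $r_k=V_k/V_j$ for the other dipoles. With sums taken over these dipoles,
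\[
Q=\frac{(1-r_0+\sum r_k)^p}{1+\sum r_k^p},\qquad r_0+\sum r_k\le3\rho_j,\qquad |\dot r_0|\le4r_0,\qquad|\dot r_k|\le4r_k .
\]
Hence $|Q-1|+|\dot Q|\le C\rho_j\le CE_j$, and \eqref{Q} is proved.

Since $0\le1-\theta_1\sech t\le2$, we also have
\begin{equation}\label{K}
K\le C,\qquad |K-1|\le C\kappa\,|\log(1-\theta_1\sech t)| .
\end{equation}
Thus $|KQ-1|+|K\dot Q|\le Cg_j$. The derivative of $(1+s)^p-1-ps$ is bounded by $C|s|$ for $|s|\le\frac12$. The estimates for $F_j$ now follow term by term. \qed

\medskip
\noindent{\bf Proof of Lemma \ref{err}.}
By admissibility we may replace $E_j$ and $Q_j[0]$ by $\hat E_j$ and $\hat Q_j$, with an error $O(\kappa^2)$ in $Y$ and hence in $L^1(\CC)$. Below, $k$ runs over the two other dipoles in the cluster of $U_j$. Recall that the three lengths $\ell_j,\ell_k$ are comparable, and that $(\ell_j/\ve)^{N-2}=\kappa\tau_j^2$.

If $|x-x_j|\le\ve/2$, then $U_k\le C\kappa\,\ell_j^{-a}$, so $U_k/U_j\le C\kappa\Phi$ by \eqref{Phi}. If $|x-x_j|\ge\ve/2$, then $U(y)\le C\kappa$, so $1\le C\kappa\Phi$. With Lemma \ref{point}, applied to the single cluster, we obtain
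\begin{equation}\label{hat}
\hat E_j+|\hat Q_j-1|\le C\min\{1,\kappa\Phi\}.
\end{equation}
We know that $\Phi\in L^1(\CC)$, $\min\{1,\Phi\}\in Y$ and $e^{|t|/2}\Phi\min\{1,\Phi\}\in L^1(\CC)$. Hence $\|\hat E_j\|_{L^1}=O(\kappa)$. By dominated convergence, $\|\hat E_j\|_Y=o(1)$ and
\[
\kappa^{-1}\|\hat E_j\|_2^2\le C\int_\CC e^{|t|/2}\,\Phi\min\{1,\kappa\Phi\}=o(1).
\]
Since $\sech^2t$ and $\log(1-\theta_1\sech t)$ belong to $Y$, this proves \eqref{g}.

Next fix $y$, in the coordinates of $U_j$, and let $\kappa\to0$. Then $|x-x_k|/\ve\to1$. By the behavior of $U$ at infinity,
\[
\frac{U_k}{\kappa\,U_j}\sim\frac{2^\nu}{\kappa}\Big(\frac{\ell_j}{\ell_k}\Big)^a\Big(\frac{\ell_k}\ve\Big)^{2\nu}\Lambda^{-\nu}\sim2^\nu\tau_j\tau_k\,\Lambda^{-\nu},
\]
uniformly in the parameters. Since $p\ge p_S>1$, we have $\kappa^{-1}(U_k/U_j)^p\to0$. Using \eqref{tau}, we find the pointwise limits
\[
\frac{\hat Q_j-1}\kappa\to2^\nu p_S\,m_j\Lambda^{-\nu},\qquad \frac{K-1}\kappa\to(p_S-1)\log(1-\theta_1\sech t).
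\]
By \eqref{hat} and \eqref{K}, these limits also hold in $L^1(\CC)$, uniformly in the parameters. Now
\[
F_j(0)=\kappa(1+\kappa)\sech^2t-\beta(K-1)-\beta K(Q_j[0]-1).
\]
Since $\beta\to\nu^2$ and $\nu^2(p_S-1)=N-2$, we conclude that $\kappa^{-1}A(F_j(0))\to c_1-c_2m_j$. This is \eqref{bal}. \qed

\medskip
\noindent{\bf Proof of Lemma \ref{top}.}
Over $I^d\times(\RR/\pi\mathbb Z)^d$, consider the sum of $d$ trivial line bundles and of the $d$ M\"obius bundles pulled back from the circle factors. Its rank equals the dimension of the base. Both $s=(A_j,B_j)_j$ and $s_0=(m_*-m_j,\sin\alpha_j)_j$ are sections of this bundle.

By the sign condition, no convex combination of $s$ and $s_0$ vanishes at a point with $m\in\partial(I^d)$. So $s$ and $s_0$ have the same intersection number modulo $2$ with the zero section, by its homotopy invariance (see \cite[Chapter 5]{Hi}). The section $s_0$ has exactly one zero, and it is transversal. Hence $s$ has a zero. \qed

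\subsection{Some open questions}
The construction of the cell leaves several points undecided.

\medskip
\noindent{\bf Question 1.} Does $\Delta u+u^p=0$ have a positive solution of finite energy in $\RR^N$ for every $p>p_S$? This would be the first step towards Theorem \ref{th1}(b) in the whole supercritical range.

\medskip
\noindent{\bf Question 2.} What is the least number of singular points of such a solution? For $p$ close to $p_S$ it lies between two and six.

\medskip
\noindent{\bf Question 3.} For which closed sets $\mathcal A$ can the additional points $\mathcal D$ in Theorem \ref{th2} be avoided?

\section{The bounded domain case: proofs of Theorems \ref{th1} and \ref{th2}}

From now on $\Omega$ is bounded and $\kappa\in(0,\kappa_N)$ is fixed. Since $\kappa_N$ does not depend on the number of clusters, it suffices to produce admissible configurations with many clusters, and then to pass to the limit.

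\subsection{Adding a cluster}

\begin{lemma}\label{add}
Consider an admissible configuration in $\Omega$, possibly empty, and a point $\xi\in\Omega$ outside its discs. For all small $\ve>0$, the configuration obtained by adding a cluster with center $\xi$ and size $\ve$ is admissible.
\end{lemma}

\noindent{\bf Proof.} We mark with a star the quantities of the enlarged configuration, and speak of old and new dipoles. The inequality that defines admissibility is strict. So it is enough to show that, as $\ve\to0$ and uniformly in the parameters,
\begin{equation}\label{conv}
\begin{aligned}
\|E_j^*-E_j\|_Y+\|Q_j^*[0]-Q_j[0]\|_Y&\to0\quad\hbox{for old }j,\\
\|E_j^*-\hat E_j\|_Y+\|Q_j^*[0]-\hat Q_j\|_Y&\to0\quad\hbox{for new }j.
\end{aligned}
\end{equation}
The angles matter only modulo $2\pi$. By compactness, we may therefore argue along a sequence $\ve\to0$ for which the parameters converge. We use dominated convergence.

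Choose $r>0$ such that $B(\xi,2r)$ is contained in $\Omega$ and misses the old discs. The old dipoles are uniformly bounded in $B(\xi,r)$. By \eqref{small}, the new ones tend to zero uniformly outside $B(\xi,r)$. In particular $\mu^*-\mu\to0$, and $h^*-h\to0$ uniformly, where $h$ and $h^*$ are computed at $\psi=0$.

We claim that \eqref{crude} holds for $E_j^*$ with a constant independent of $\ve$. For old $j$, the sum $\mu^*+\sum_{k\ne j}U_k$ is uniformly bounded within a fixed distance of the poles of $U_j$. For new $j$, it is at most a fixed multiple of $\ell_j^{-a}$ in the region $|y|\le2$. In both cases the claim follows from \eqref{Phi}, because the number of dipoles is fixed. By Lemma \ref{point} and \eqref{hat}, all the differences in \eqref{conv} are then dominated by a fixed multiple of $e^{-3|t|/8}\in Y$.

It remains to check convergence almost everywhere. The quantities $\Gamma$, $\rho_j$ and $Q[0]$ are homogeneous of degree zero in the numbers $U_k$, $\mu$, $h$. Dividing these numbers by $\max_kU_k$, we see that the three quantities change by an amount tending to zero when the numbers are changed by amounts negligible compared with $U_j$. Here an absent dipole counts as $U_k=0$.

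Fix $y$, and let $x$ be the corresponding point in the coordinates of $U_j$. Suppose that $j$ is old. For all $y$ but one, $x$ stays away from $\xi$. Then the new dipoles tend to zero at $x$, while $U_j(x)$ stays bounded below. This gives the first line of \eqref{conv}. Suppose that $j$ is new. Then $x\to\xi$ and $U_j(x)\to\infty$, while the old dipoles, $\mu^*$ and $h^*$ stay bounded at $x$. This gives the second line. \qed

\subsection{Proof of Theorems \ref{th1} and \ref{th2}}
We begin with a single cell.

\medskip
\noindent{\bf Proof of Theorem \ref{th1}(a).}
By Lemma \ref{add}, one sufficiently small cluster forms an admissible configuration. Proposition \ref{main} gives a finite energy solution $u=V-h$, where $h$ is bounded and $V$ is comparable to $U_1+U_2+U_3$. Its singular set consists of the six poles. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{th2} and of Theorem \ref{th1}(b).}
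Fix $\eta>0$. Take a sequence $\zeta_n\in\mathcal A$ in which every point of a countable dense subset of $\mathcal A$ appears infinitely often. We choose clusters by induction.

Suppose that the first $n-1$ have been chosen. Their discs are nowhere dense, because $N\ge3$. So there is $\xi_n\in\Omega$ outside these discs with $|\xi_n-\zeta_n|<1/n$. Let $\mathcal B_n\subset\Omega$ be a ball with center $\xi_n$ and radius less than $1/n$. If $\mathcal A$ is the closure of an open set $\mathcal O\subset\Omega$, we also arrange that $\mathcal B_n\subset\mathcal O$.

Let $W_n$ be the sum of the three dipoles of a cluster with center $\xi_n$ and size $\ve_n$. By Lemma \ref{add} and \eqref{small}, we can take $\ve_n$ so small that the first $n$ clusters form an admissible configuration, the new disc lies in $\mathcal B_n$, and, for all values of the parameters,
\begin{equation}\label{choice}
W_n\le2^{-n}\quad\hbox{outside }\mathcal B_n,\qquad \|W_n\|_{L^{p+1}(\RR^N)}\le2^{-n}\eta .
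\end{equation}

Let $u^{(n)}$ be the solution that Proposition \ref{main} associates with the first $n$ clusters, and let $U_j^{(n)}$ be its dipoles. Their parameters may depend on $n$. By \eqref{choice}, the harmonic correction lies between $0$ and $2$. Hence
\begin{equation}\label{two}
\frac12\sum_{j\le3n}U_j^{(n)}-2\le u^{(n)}\le2\sum_{j\le3n}U_j^{(n)}\quad\hbox{in }\Omega .
\end{equation}
Testing the equation with $u^{(n)}$ and using \eqref{choice}, we get
\begin{equation}\label{energy}
\int_\Omega|\nabla u^{(n)}|^2=\int_\Omega(u^{(n)})^{p+1}\le(2\eta)^{p+1}.
\end{equation}

Along a subsequence, $u^{(n)}$ converges to some $u\ge0$ weakly in $H^1_0\cap L^{p+1}$ and almost everywhere. Then $(u^{(n)})^p\rightharpoonup u^p$ in $L^{(p+1)/p}$. So $u$ satisfies the weak form of the equation, as well as the bounds in \eqref{energy}.

By a diagonal argument, we may also assume that the parameters of each cluster converge, with the angles taken in $[0,2\pi]$. Let $U_j$ be the limiting dipoles and $\mathcal D$ the set of their poles. Since the poles of the $n$-th cluster lie in $\mathcal B_n$, the set of accumulation points of $\mathcal D$ is contained in $\mathcal A$, and $\bar{\mathcal D}=\mathcal A\cup\mathcal D$.

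By \eqref{two}, $u\ge\frac12U_j-2$ for every $j$. So $u$ is not zero, and being superharmonic it is positive. Its singular set contains $\mathcal D$ and is closed, so it contains $\mathcal A\cup\mathcal D$.

Conversely, let $x_0\in\bar\Omega\setminus(\mathcal A\cup\mathcal D)$. There are an integer $n_0$ and a neighborhood of $x_0$ which misses $\mathcal B_n$ for all $n>n_0$. In this neighborhood, \eqref{choice} and \eqref{two} give
\[
u\le2\sum_{j\le3n_0}U_j+2,
\]
and the right hand side is bounded near $x_0$. Thus the singular set is exactly $\mathcal A\cup\mathcal D$.

If $\mathcal A=\bar{\mathcal O}$, then $\mathcal D\subset\mathcal A$. Since $\eta$ was arbitrary, Theorem \ref{th2} is proved. The choice $\mathcal O=\Omega$ gives Theorem \ref{th1}(b). \qed

\end{document}
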